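# The two-phase problem for caloric and elliptic measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega_1,\Omega_2$ be arbitrary disjoint bounded open sets in space-time. We prove that where their caloric measures are mutually absolutely continuous, they are carried by countably many regular Lip(1,1/2) graphs and are absolutely continuous with respect to parabolic surface measure. The corresponding result holds for two different divergence form operators, parabolic or elliptic, whose coefficients satisfy a square Dini condition at almost every point in question. This condition is sharp. The proof uses neither singular integrals nor monotonicity formulas.

## 1. Introduction

### Known results

The two-phase problem asks what the relation between the harmonic measures of two disjoint domains says about their common boundary. Bishop [Bi] conjectured that mutual absolute continuity forces rectifiability and absolute continuity with respect to surface measure. After work of Kenig, Preiss and Toro [KPT], this was proved by Azzam, Mourgoglou, Tolsa and Volberg [AMT, AMTV]. Their proof rests on the Alt–Caffarelli–Friedman formula and on the Riesz transform. A quantitative theory followed. In particular, Tolsa and Toro [TT] showed that for Reifenberg flat domains, $\log(d\omega^-/d\omega^+)\in\mathrm{VMO}$ exactly when the domain is chord-arc with normal in VMO.

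Beyond the Laplacian, the basic rectifiability theorem has been largely open. To my knowledge, the best results are these.

* **The heat equation.** Mourgoglou and Puliatti [MP] proved that tangent measures are flat and that the parabolic dimension is $n+1$. They assume boundary regularity and a capacity condition, and do not obtain rectifiability or absolute continuity. The recent results [BHMN2, MMP2] concern the one-phase problem.
* **Two different elliptic operators.** Goering and Skorobogatova [GS] proved flatness of tangent measures and codimension one, for complementary NTA domains and quasicontinuous coefficients. They conjectured that the conclusion of [AMTV] holds.
* **One elliptic operator.** The full conclusion is known for Hölder coefficients (Puliatti [Pu]) and for a subclass of the Dini continuous coefficients (Merlo, Mourgoglou and Puliatti [MMP1]).

### New results

Write $z=(x,t)\in\mathbb R^n\times\mathbb R$, with $n\ge1$, and $\|z\|=\max(|x|,|t|^{1/2})$. Let $Q_r(z)$ denote the open balls and $\mathcal H_p^{n+1}$ the $(n+1)$-dimensional Hausdorff measure of this metric. Put $Q_r=Q_r(0)$. The operators $\nabla$ and $\operatorname{div}$ act in $x$.

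A *regular graph* is, after an orthogonal change of $x$, a set $\{x_n=\psi(x',t)\}$, where $\psi$ is Lipschitz for the parabolic metric and $D_t^{1/2}\psi$ is in parabolic BMO. Here $D_t^{1/2}$ has symbol $|\tau|^{1/2}$. Among parabolic Lipschitz graphs, these are exactly the ones whose caloric measure is an $A_\infty$ weight [LM, BHMN1].

Fix $\Lambda\ge1$. A real measurable matrix $A(x,t)$, not necessarily symmetric, is *elliptic* if $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$. Given elliptic $A_1,A_2$ and sets $\Omega_1,\Omega_2$, put
$$\operatorname{osc}(z,r)=\sum_{i=1}^2\min_{B_i}\Big(\frac1{|Q_r|}\int_{Q_r(z)\cap\Omega_i}|A_i-B_i|^2\Big)^{1/2},$$
where $B_i$ ranges over constant elliptic matrices. Our hypothesis on the coefficients is
$$\int_{0}\operatorname{osc}(z,r)^2\,\frac{dr}r<\infty.\tag{D}$$
It is automatic for the heat equation. It imposes no relation between $A_1$ and $A_2$, and it does not imply continuity at $z$.

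**Theorem A.** *Let $\Omega_1,\Omega_2\subset\mathbb R^{n+1}$ be disjoint bounded open sets. Let $\omega_i$ be the parabolic measure of $\partial_t-\operatorname{div}A_i\nabla$ in $\Omega_i$, with any pole. Suppose that $\omega_1$ and $\omega_2$ are mutually absolutely continuous on a Borel set $E\subset\partial\Omega_1\cap\partial\Omega_2$, and that (D) holds at $\omega_1$-a.e. $z\in E$. Then there is a Borel set $E'\subset E$ with $\omega_i(E\setminus E')=0$ such that:*

1. *$E'$ is contained in a countable union of regular graphs;*
2. *$\omega_1$, $\omega_2$ and $\mathcal H_p^{n+1}$ are mutually absolutely continuous on $E'$;*
3. *$|\Omega_i\cap Q_r(z)|/|Q_r|\to1/2$ as $r\to0$, for $z\in E'$ and $i=1,2$.*

By (3), the caloric measures of three disjoint bounded open sets cannot be mutually absolutely continuous on a set of positive measure. This was proved in [MP] for quasi-regular sets.

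**Theorem B.** *Let $\Omega_1,\Omega_2\subset\mathbb R^n$, $n\ge2$, be disjoint bounded open sets, and let $\omega_i$ be the elliptic measure of $\operatorname{div}A_i(x)\nabla$ in $\Omega_i$. Suppose that $\omega_1$ and $\omega_2$ are mutually absolutely continuous on a Borel set $E\subset\partial\Omega_1\cap\partial\Omega_2$, and that (D), with Euclidean balls, holds $\omega_1$-a.e. on $E$. Then there is an $(n-1)$-rectifiable set $E'\subset E$ with $\omega_i(E\setminus E')=0$ on which $\omega_1$, $\omega_2$ and $\mathcal H^{n-1}$ are mutually absolutely continuous.*

This proves the conjecture of [GS] under (D), without the NTA hypothesis. Section 8 shows that (D) is the right threshold, and in particular that continuity alone does not suffice.

Both theorems follow from a local one. A *pair* in an open set $U\subset\mathbb R^{n+1}$ consists of functions $u_1,u_2\ge0$, with $u_i,\nabla u_i\in L^2_{loc}(U)$, such that
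$$u_1u_2=0\ \text{ a.e.},\qquad \mu_i:=\operatorname{div}(A_i\nabla u_i)-\partial_tu_i\ge0 .$$
Thus the $\mu_i$ are Radon measures. For a pair, we define $\operatorname{osc}$ using $\Omega_i=\{u_i>0\}$.

**Theorem C.** *Let $(u_1,u_2)$ be a pair, and let $E$ be a Borel set on which (D) holds. Then $\min(\mu_1,\mu_2)|_E$ is carried by countably many regular graphs and is absolutely continuous with respect to $\mathcal H_p^{n+1}$. At almost every point for this measure, both sets $\{u_i>0\}$ have density $1/2$.*

### Method

At a typical point, $\mu_1$ is close to a multiple of $\mu_2$ at all small scales. Measured in a weak norm, the errors are *square summable* over scales, by martingale orthogonality. We prove an excess decay estimate that is linear in this weak norm. It follows that the distances from $(u_1,u_2)$ to pairs of half-space solutions are square summable. A second orthogonality argument shows that the normals converge, and an entropy estimate gives absolute continuity.

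Several ideas have precedents. The blow-up scheme of Section 5 descends from [KPT]. Lemma 4.2 adapts Caffarelli's asymptotic development at a touching ball [CS, Ch. 11]; for elliptic relatives see [AM, GS]. The weak norm is a variant of Tolsa's $\alpha$-numbers, used for pairs of measures by Orponen [Or]. Section 7 is a parabolic relative of the criterion of Azzam, Tolsa and Toro [ATT], with a Whitney gluing in the style of David and Semmes.

## 2. Preliminaries

### Theorem C implies Theorems A and B

Drop the index $i$ and let $p$ be the pole. We use only the following consequence of Perron's construction: $\int v\,d\omega\le v(p)$ for every supersolution $v\in C(\overline\Omega)$, with equality for solutions.

Let $\Gamma$ be Aronson's fundamental solution [Ar], and put
$$G(z)=\Gamma(p,z)-\int\Gamma(\zeta,z)\,d\omega(\zeta).$$
For bounded, compactly supported $f\ge0$, the function $\int\Gamma(\cdot,z)f(z)\,dz$ is a continuous supersolution. It is a solution in $\Omega$ if $f=0$ there. Hence $G\ge0$ a.e., and $G=0$ a.e. outside $\Omega$. By Fubini, $(\partial_t+\operatorname{div}A^T\nabla)G=\omega$ away from $p$.

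The functions $\int\min(\Gamma(\zeta,\cdot),N)\,d\omega(\zeta)$ are weak adjoint supersolutions lying between $0$ and $\Gamma(p,\cdot)$. Caccioppoli's inequality, with $N\to\infty$, gives $\nabla G\in L^2_{loc}$ away from $p$.

After reversing time, $(G_1,G_2)$ is therefore a pair away from the poles. On $E$, the measures $\omega_i$ and $\min(\omega_1,\omega_2)$ have the same null sets. Theorem C gives $\omega_1|_E=f\,\mathcal H_p^{n+1}|_\Sigma$, where $\Sigma$ is a countable union of regular graphs. Take $E'=E\cap\Sigma\cap\{f>0\}$, less a null set. This proves Theorem A.

For Theorem B, replace $\Gamma$ by the Green function of a large ball, and regard $G_i$ as independent of $t$. Then $\mu_i=\omega_i\times dt$. Time slices of regular graphs are Lipschitz graphs, and $\mathcal H^{n-1}(Z)=0$ implies $\mathcal H_p^{n+1}(Z\times[0,1])=0$. Fubini's theorem finishes the proof.

### Estimates

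Constants depend on $n$ and $\Lambda$ unless indicated. Write $\langle f\rangle_Q$ for the Lebesgue average, $T_r(x,t)=(rx,r^2t)$, and $\|\varphi\|_r=\|\varphi\circ T_r\|_{C^2}$. For constant elliptic $B$, put $L_B=\operatorname{div}B\nabla-\partial_t$.

We use the De Giorgi–Nash–Moser theory [Mo]. The interior Hölder norm of a solution is bounded by its $L^1$ norm. For a pair and $s<1$, local boundedness and Caccioppoli's inequality give
$$\sup_{Q_{sr}(z)}u_i+r\langle|\nabla u_i|^2\rangle_{Q_{sr}(z)}^{1/2}+r^{-n}\mu_i(Q_{sr}(z))\le C_s\langle u_i\rangle_{Q_r(z)}.\tag{2.1}$$

**Lemma 2.1.** *Suppose $L_{B_j}f_j=m_j+\operatorname{div}G_j$, where $m_j\ge0$ and $f_j,G_j$ are bounded in $L^1_{loc}$. Then $(f_j)$ is precompact in $L^1_{loc}$.*

*Proof.* The $m_j$ have locally bounded mass. For a cutoff $\chi$, we get $L_{B_j}(\chi f_j)=m_j'+\operatorname{div}G_j'$, where $m_j',G_j'$ have bounded mass and lie in a fixed compact set. Convolve with the fundamental solution of $L_{B_j}$. These kernels and their gradients are precompact in $L^1_{loc}$, so the Riesz–Kolmogorov criterion applies. ∎

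### Models and excess

A *model* on $Q_r(z)$ is a triple $(a_1,a_2,\ell)$, where $a_i>0$, $\ell=\nu\cdot x-c$, $|\nu|=1$ and $|\ell(z)|\le r/2$. Put $\ell_1=\ell^+$ and $\ell_2=\ell^-$. The *error* of the model is
$$\frac1r\sum_i\big\langle|u_i/a_i-\ell_i|\big\rangle_{Q_r(z)}.$$
The *excess* $e(z,r)$ is the infimum of these errors. It is upper semicontinuous and at most $2$. Passing to $Q_s(y)\subset Q_r(z)$ multiplies an error by at most $(r/s)^{n+3}$.

The weak distance between $\mu_1$ and the multiples of $\mu_2$ is
$$\alpha(z,r)=\frac1{\mu_1(Q_{r/2}(z))}\inf_{\kappa\ge0}\ \sup\Big\{\Big|\int\varphi\,d(\mu_1-\kappa\mu_2)\Big|:\varphi\in C_c^\infty(Q_{r/2}(z)),\ \|\varphi\|_r\le1\Big\}.$$
The quantities $e$, $\alpha$ and $\operatorname{osc}$ are invariant under parabolic rescaling, orthogonal changes of $x$, and multiplication of each $u_i$ by its own positive constant.

Let $\sigma_\ell=\Delta\ell^+$ be surface measure on $\{\ell=0\}$. Let $B_i$ attain the minimum in $\operatorname{osc}(z,r)$, and put $\lambda_i=B_i\nu\cdot\nu$. Then
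$$L_{B_i}u_i=\mu_i+\operatorname{div}\big((B_i-A_i)\nabla u_i\big),\qquad L_{B_i}\ell_i=\lambda_i\sigma_\ell.\tag{2.2}$$
Since $\nabla u_i=0$ a.e. on $\{u_i=0\}$, (2.1) shows that a model of error $\varepsilon\le1$ satisfies
$$\Big|\int\varphi\,d(\mu_i-a_i\lambda_i\sigma_\ell)\Big|\le C\big(\varepsilon+\operatorname{osc}(z,r)\big)a_ir^{n+1}\|\varphi\|_r\quad\text{for }\varphi\in C_c^\infty(Q_{3r/4}(z)).\tag{2.3}$$

**Lemma 2.2.** *If two models on $Q_r(z)$ have errors at most $\varepsilon$, and $\varepsilon$ is small, then*
$$|a_i'/a_i-1|+|\nu-\nu'|+r^{-1}|\ell(z)-\ell'(z)|\le C\varepsilon.$$

*Proof.* Take $Q_r(z)=Q_1$. Both $a_i$ and $a_i'$ are comparable to $\|u_i\|_1$. So $b=a_i'/a_i\approx1$ and $\|\ell_i-b\ell_i'\|_1\le C\varepsilon$. There is a ball of radius $\approx1$ on which $\ell_i\ge1/8$, and $\ell_i'>0$ on at least half of it. On that half both functions are affine. Hence the coefficients of $\ell-b\ell'$ are $O(\varepsilon)$. Now use $|\nu|=|\nu'|=1$. ∎

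## 3. Linearization

**Lemma 3.1.** *There is $C_0=C_0(n,\Lambda)$ with the following property. Let $(u_1^j,u_2^j)$ be pairs in $Q_1$ for which the model $(1,1,\ell^j)$, $\ell^j=x_n-c_j$, has error $\varepsilon_j>0$. Put $V_i^j=(u_i^j-\ell_i^j)/\varepsilon_j$. Assume that $\varepsilon_j,c_j\to0$, that $\operatorname{osc}^j(0,1)+\alpha^j(0,1)=o(\varepsilon_j)$, and that*
$$\lim_{\tau\to0}\limsup_{j\to\infty}\int_{Q_{1/4}\cap\{|x_n|<\tau\}}|V_1^j|+|V_2^j|=0.\tag{3.1}$$
*Then $\limsup_j e^j(0,\theta)/\varepsilon_j\le C_0\theta$ for every $\theta\in(0,1/8]$.*

*Proof.* We may pass to subsequences. Assume $B_i^j\to B_i$, and write $L_i=L_{B_i}$, $\lambda_i=(B_i)_{nn}$ and $\sigma=\sigma_{x_n}$.

*The limit.* By (2.1) and (2.2),
$$L_{B_i^j}V_i^j=\varepsilon_j^{-1}(\mu_i^j-\lambda_i^j\sigma_{\ell^j})+\operatorname{div}G_i^j,\qquad G_i^j\to0\ \text{ in }L^1(Q_{1/2}).\tag{3.2}$$
Lemma 2.1 applies away from $\{x_n=0\}$. With (3.1), it gives $V_i^j\to V_i$ in $L^1(Q_{1/4})$.

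We may assume $u_2^j\to x_n^-$ a.e. Then at a.e. point with $x_n<0$ we have $u_1^j=0$ for large $j$. Thus $V_1=0$ on $\{x_n<0\}$. Likewise $V_2=0$ on $\{x_n>0\}$.

By hypothesis there are $\kappa_j$ with $\varepsilon_j^{-1}(\mu_1^j-\kappa_j\mu_2^j)\to0$ in distributions on $Q_{1/2}$. Since $\mu_i^j\to\lambda_i\sigma$, we have $\kappa_j\to\lambda_1/\lambda_2$. Combining the two equations (3.2) gives
$$\lambda_1^{-1}L_1V_1-\lambda_2^{-1}L_2V_2=\gamma\sigma$$
for a constant $\gamma$. Testing shows $|\gamma|\le C$.

Put $h=V_1-V_2-\gamma x_n^+$. On $\{x_n>0\}$ let $\lambda=\lambda_1$, and let $b$ be the symmetric part of $B_1/\lambda_1$. On $\{x_n<0\}$ use the index $2$ instead. Then $b_{nn}=1$, and in distributions
$$\partial_n\Big(\partial_nh+2\sum_{p<n}b_{np}\partial_ph\Big)=\lambda^{-1}\partial_th-\sum_{p,q<n}b_{pq}\partial_p\partial_qh.\tag{3.3}$$

*Regularity of $h$.* We claim that in $Q_{1/8}$ the function $h$ is Lipschitz and has bounded second derivatives on each side of $\{x_n=0\}$, with bounds $C\|h\|_1$.

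Call the variables $(x',t)$ tangential. Equation (3.3) is invariant under tangential translations, so it suffices to prove the claim after tangential mollification. All tangential derivatives are then locally in $L^1_{x_n}L^\infty_{x',t}$.

Read (3.3) as an ODE in $x_n$. The expression in parentheses is locally bounded, and hence so is $h$. The same holds for every tangential derivative of $h$. Therefore $\partial_nh$ and its tangential derivatives are locally bounded, and so is $\partial_n^2h$ on each side. These bounds involve finitely many tangential derivatives, which it remains to bound by $C\|h\|_1$.

We now know that $h$ is a weak solution of $\lambda^{-1}\partial_th=\operatorname{div}(M(x_n)\nabla h)$, where $M$ has symmetric part $b$. The substitution $y_n=x_n/\lambda$ removes the factor $\lambda^{-1}$. So the interior Hölder estimate holds for $h$ and its tangential differences. Iterating it on difference quotients, as in [CC, §5.3], bounds each tangential derivative by $C\|h\|_1$. This proves the claim.

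*A better model.* Let $P(x')=h(0)+\nabla_{x'}h(0)\cdot x'$. By Taylor's formula, there are constants $q_i$ such that on $Q_\theta$
$$V_1=(P+q_1x_n)1_{\{x_n>0\}}+O(\theta^2),\qquad V_2=-(P+q_2x_n)1_{\{x_n<0\}}+O(\theta^2).$$
Put $\tilde\ell^j=\ell^j+\varepsilon_jP$. The functions $\varepsilon_j^{-1}[(1+\varepsilon_jq_i)\tilde\ell_i^j-\ell_i^j]$ converge boundedly a.e. to these two main terms. After normalizing $|\nabla\tilde\ell^j|$, we obtain models on $Q_\theta$ with error at most $(C\theta+o(1))\varepsilon_j$. ∎

From now on, fix $\theta=2^{-m}\le1/8$ with $C_0\theta\le1/8$.

## 4. Exact pairs

A pair is *exact* if $A_i=B_i$ is constant and $\mu_1=\kappa\mu_2$ for a constant $\kappa>0$. We identify it with $w=u_1-\kappa u_2$. With $L_i=L_{B_i}$, we then have
$$L_1w^+=L_2w^-\ge0.$$
Also $\partial_tw=\operatorname{div}(a\nabla w)$, where $a=B_1$ on $\{w>0\}$ and $a=B_2$ elsewhere. So the interior Hölder estimate applies to $w$ minus any constant. In particular, locally bounded families of exact pairs are compact under locally uniform convergence.

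**Lemma 4.1.** *There is $\delta_1>0$ such that, if an exact pair in $Q_1$ has a model with error $\varepsilon\le\delta_1$ and $|\ell(0)|\le\delta_1$, then $e(0,\theta)\le\varepsilon/4$.*

*Proof.* The case $\varepsilon=0$ is trivial. Normalize so that $a_i=1$ and $\nu=e_n$. Arguing by contradiction with Lemma 3.1, it suffices to prove that, for small $\varepsilon$,
$$\int_{Q_{1/4}\cap\{|x_n|<\tau\}}\sum_i|u_i-\ell_i|\le C\tau\varepsilon.\tag{4.1}$$

By (2.3), $\kappa=\lambda_1/\lambda_2+O(\varepsilon)$. Put $v_1=w^+$, $v_2=w^-$, $W_1=\ell^+$ and $W_2=(\lambda_1/\lambda_2)\ell^-$. Then $\|v_i-W_i\|_1\le C\varepsilon$, and for both $i$ we have $L_iv_i=\mu_1$ and $L_iW_i=\lambda_1\sigma_\ell$. We claim that
$$L_1|v_1-W_1|+L_2|v_2-W_2|\ge0.\tag{4.2}$$
Shifting $\ell$ slightly and taking a limit, we may assume $\mu_1(\{\ell=0\})=0$. Put $M_i=\max(v_i,W_i)$, so that $L_iM_i\ge0$. Since $|v_i-W_i|=2M_i-v_i-W_i$, the claim is that
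$$L_1M_1+L_2M_2\ge\mu_1+\lambda_1\sigma_\ell.$$
The two measures on the right are mutually singular, so we can treat them separately.

We have $M_1=v_1$ on $\{\ell<0\}$ and $M_2=v_2$ on $\{\ell>0\}$. Hence the left side dominates $\mu_1$.

If $f$ is continuous and $L_if$ is a measure, mollification gives Kato's inequality $L_if^+\ge1_{\{f>0\}}L_if$. When $f\ge0$, this says that $L_if\ge0$ on $\{f=0\}$. Taking $f=M_i-W_i$ gives $L_iM_i\ge\lambda_1\sigma_\ell$ on $\{v_i=0\}$. These two sets cover $Q_1$, so the left side also dominates $\lambda_1\sigma_\ell$. This proves (4.2).

Choose a smooth concave $\zeta$ on $[-1,1]$ with $0\le\zeta\le C\tau$, $|\zeta'|\le C\tau$, and $\zeta''\le-1$ on $[-\tau,\tau]$. Let $\chi\ge0$ be a cutoff equal to $1$ on $Q_{1/4}$. Testing (4.2) with $\chi\,\zeta(x_n)$ gives
$$0\le\sum_i\int|v_i-W_i|\,\big(\lambda_i\chi\zeta''+C\tau\big).$$
Since $|W_2/\kappa-\ell^-|\le C\varepsilon$, this implies (4.1). ∎

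**Lemma 4.2.** *Let $w\not\equiv0$ be an exact pair on $\mathbb R^{n+1}$ with polynomial growth and $w(0)=0$. For every $\delta>0$, some ball $Q_s(y)$ has a model with $\ell(y)=0$ and error less than $\delta$.*

*Proof.* *A touching point.* For some $t_0$, the function $w(\cdot,t_0)$ has both a zero and a nonzero value. Otherwise $w(\cdot,0)\equiv0$, and there is a maximal time interval on which $w$ has a strict sign. There $w$ solves a constant coefficient equation, and $w$ vanishes identically at a finite endpoint. This contradicts the strong minimum principle at a right endpoint, and Tychonoff's uniqueness theorem at a left endpoint.

By symmetry, assume $w>0$ on $\{|x-x_0|\le\rho,\ |t-t_0|\le\rho\}$. Take a smooth $\chi\ge0$ supported in $(t_0-\rho,t_0+\rho)$, with $\chi(t_0)=1$. Increase $s$ from $0$ until the set
$$\{|t-t_0|\le\rho,\ d\ge0\},\qquad d=\rho+s\chi(t)-|x-x_0|,$$
first contains a zero $z_*=(x_*,t_*)$ of $w$. Then $\chi(t_*)>0$ and $d(z_*)=0$. Near $z_*$, the function $d$ is smooth, $|\nabla d|=1$, and $w>0$ on $\{d>0\}$. Hopf's lemma for $w^+$ and the usual boundary barrier for the subsolution $w^-$ give
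$$w^+\ge c\,d^+,\qquad w^-\le C\,d^-\quad\text{near }z_*.$$
Here and below, constants may depend on $w$. Translate and rotate so that $z_*=0$ and $\nabla d(0)=e_n$.

*Linear growth.* The function $N(r)=r^{-1}\sup_{Q_r}|w|$ is bounded on $(0,1]$. If not, choose $s_j\to0$ with $N(s_j)\to\infty$ and $N\le N(s_j)$ on $[s_j,1]$. A limit of $w\circ T_{s_j}/(s_jN(s_j))$ is an entire exact pair. It is nonzero and nonnegative, has linear growth, and vanishes at $0$. Being nonnegative, it is annihilated by $L_1$, so it is an affine function of $x$. This is impossible.

Hence a subsequence of $r^{-1}w\circ T_r$ converges, as $r\to0$, to an entire exact pair $v$ with
$$|v(z)|\le C\|z\|,\qquad v^+\ge c\,x_n^+,\qquad v^-\le C\,x_n^-.$$

*A second blow-up.* Let $\gamma=\limsup v^-/x_n^-$ as $z\to0$ within $\{x_n<0\}$. Let $\tilde v$ be a limit of $v_j=s_j^{-1}v\circ T_{s_j}$, with $s_j\to0$. Then $\tilde v^-\le\gamma x_n^-$. We claim that equality holds for $t<0$.

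Suppose it fails at a point $y$ with negative time coordinate. Fix $R>2\|y\|$ and put $D=Q_R\cap\{x_n<0\}$. For suitable $\gamma_j\to\gamma$, the functions $\gamma_jx_n^--v_j^-$ are nonnegative $L_2$-supersolutions in $D$. For large $j$, they exceed a fixed positive constant on a fixed neighbourhood of $y$. By comparison and Hopf's lemma, they are at least $c'x_n^-$ near $0$, with $c'>0$ independent of $j$. So $\gamma\le\gamma_j-c'$, a contradiction.

It follows that on $\{t<0\}$ we have $L_1(\tilde v^+-ax_n^+)=0$, where $a=\gamma\lambda_2/\lambda_1$. If $\gamma=0$, the strong minimum principle and $\tilde v(0)=0$ contradict $\tilde v^+\ge cx_n^+$. So $\gamma>0$, and $\tilde v^+-ax_n^+$ vanishes on $\{x_n<0,\ t<0\}$. By analyticity in $x$,
$$\tilde v=ax_n^+-\gamma x_n^-\quad\text{for }t<0.$$
Since $\tilde v$ is a locally uniform limit of rescalings of $w$, the lemma follows. ∎

## 5. Flatness almost everywhere

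Fix a pair and a set $E$ as in Theorem C. Besicovitch's covering theorem holds for parabolic balls [It], so Radon measures can be differentiated. Also $\operatorname{osc}(z,r)\le C\operatorname{osc}(z,s)$ for $r\le s\le2r$. Hence at $\min(\mu_1,\mu_2)$-a.e. $z\in E$ there is $\kappa(z)\in(0,\infty)$ such that, as $r\to0$,
$$\frac{|\mu_1-\kappa(z)\mu_2|(Q_r(z))}{\mu_1(Q_r(z))}\to0,\qquad\operatorname{osc}(z,r)\to0,\qquad\liminf\frac{\mu_i(Q_r(z))}{r^{n+2}}>0.\tag{5.1}$$

Write $\mu=\mu_1$. By Egorov's theorem, it suffices to prove Theorem C for $\mu|_F$, where $F\subset E$ is a compact set on which (5.1) holds, the first two limits uniformly. We may also *shrink* $F$, that is, replace it by a compact subset while losing arbitrarily little measure. From now on, constants may depend on the pair and on $F$.

Put $w_z=u_1-\kappa(z)u_2$. Consider functions $w_{z_j}(z_j+T_{s_j}\cdot)/M_j$, with $z_j\in F$, $s_j\to0$ and $M_j>0$, that are bounded in $L^1(Q_1)$. By (2.1), (2.2), Lemma 2.1 and (5.1), a subsequence converges in $L^1_{loc}(Q_1)$ to an exact pair $w$. The rescalings of $\mu$ converge weakly to $L_1w^+$. We call $w$ a *blow-up*. If the sequence is bounded in $L^1_{loc}(\mathbb R^{n+1})$, we get an entire blow-up by freezing the coefficients on $Q_{R_j}$, with $R_j\to\infty$ slowly.

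**Lemma 5.1.** *There are $\delta_0,R_0>0$ such that*
$$\langle|w_z-a|\rangle_{Q_r(z)}\le\delta_0|a|\tag{5.2}$$
*fails for all $z\in F$, $r\le R_0$ and $a\ne0$.*

*Proof.* By the Hölder estimate, there is $\theta_0\le1/2$ with the following property for all small $\delta_0$. If $w$ is exact and $\langle|w\mp1|\rangle_{Q_1}\le\delta_0$, then $\pm w(0)\ge1/2$ and $|w-w(0)|\le\delta_0/4$ on $Q_{\theta_0}$. By taking blow-ups, we find $R_0=R_0(\delta_0)$ such that (5.2) at a radius $r\le R_0$ implies (5.2) at $\theta_0r$, with a new $a$ of the same sign.

Suppose (5.2) holds, say with $a>0$. Then $\{u_2>0\}$ occupies at most the fraction $\delta_0$ of $Q_s(z)$, for every $s=\theta_0^jr$. By (2.1),
$$\sup_{Q_{\theta_0s}(z)}u_2\le C\delta_0\sup_{Q_s(z)}u_2.$$
Choose $\delta_0$ with $C\delta_0\le\theta_0^3$. Then $\mu_2(Q_s(z))=O(s^{n+3})$, contrary to (5.1). ∎

**Lemma 5.2.** *After decreasing $R_0$, for each $\eta>0$ there is $\delta>0$ with the following property. If $z\in F$, $r\le R_0$, and a model on $Q_r(z)$ has error at most $\delta$, then $a_1\approx\kappa(z)a_2$ and $|\ell(z)|\le\eta r$.*

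*Proof.* The first assertion follows from (2.3) and (5.1), by testing with one bump function. Suppose $\ell(z)>\eta r$, and put $s=\delta_0\eta r/2$. For small $\delta$,
$$\langle|w_z-a_1\ell(z)|\rangle_{Q_s(z)}\le a_1s+C_\eta\delta a_1r\le\delta_0a_1\ell(z).$$
This contradicts Lemma 5.1. The case $\ell(z)<-\eta r$ is the same. ∎

**Proposition 5.3.** *For $\mu$-a.e. $z\in F$, we have $e(z,r)\to0$ as $r\to0$.*

*Proof.* *Flatness persists.* By Lemma 5.2, choose $\delta_2\le\delta_1$ so that error at most $2\delta_2$ forces $|\ell(z)|\le\delta_1r$.

Suppose $z_j\in F$, $s_j\to0$ and $e(z_j,s_j)\to\varepsilon\le\delta_2$. Take asymptotically optimal models and blow up with $M_j=a_1^js_j$. By Lemma 5.2 and Fatou's lemma, the limit has a model with error at most $\varepsilon$ and $|\ell(0)|\le\delta_1$. Lemma 4.1 and convergence in $L^1(Q_\theta)$ give
$$\limsup_j e(z_j,\theta s_j)\le\varepsilon/4.$$
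Hence there is $R_1>0$ such that $z\in F$, $r\le R_1$ and $e(z,r)\le\delta_2$ imply $e(z,\theta^jr)\le\delta_2$ for all $j$. The same inequality then gives $e(z,\theta^jr)\to0$. By Lemma 5.2, the models restrict to intermediate radii, so $e(z,s)\to0$ as $s\to0$.

*Flatness occurs.* Let $F'$ be the set of points of $F$ where $e(z,r)\not\to0$. Suppose $\mu(F')>0$, and let $z\in F'$ be a $\mu$-density point of $F'$.

By (2.1) and (5.1), $M(r)=\langle|w_z|\rangle_{Q_r(z)}\ge c_zr^2$. So we can choose $s_j\to0$ with $M(r)/r^3\le M(s_j)/s_j^3$ for $s_j\le r\le R_0$. With $M_j=M(s_j)$, we obtain a nonzero entire blow-up $w$ of polynomial growth. Lemma 5.1 and the continuity of $w$ give $w(0)=0$.

Take $Q_s(y)$ from Lemma 4.2, with $\delta$ small. By (2.3), $L_1w^+$ gives positive mass to $Q_{s/8}(y)$. Since $z$ is a density point, for large $j$ there is $z_j\in F'$ whose rescaled position lies in $Q_{s/8}(y)$. Using the same model, $e(z_j,ss_j/2)\le C\delta\le\delta_2$. By the first part, $z_j\notin F'$, a contradiction. ∎

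Together with Lemma 5.2, this proves the density assertion of Theorem C.

Shrink $F$ so that $e(z,r)\to0$ uniformly on $F$. By Lemma 5.2, models whose errors tend to $0$ satisfy $\ell(z)=o(r)$, uniformly on $F$. By (2.3),
$$\mu(Q_{2r}(z))\le C\mu(Q_r(z))\qquad\text{for }z\in F\text{ and small }r.\tag{5.3}$$

## 6. The excess is square summable

Put $r_k=2^{-k}$. All generations $k$ below are at least some large $k_0$.

**Lemma 6.1.** *For $\mu$-a.e. $z\in F$, we have $\sum_k\alpha(z,r_k)^2<\infty$.*

*Proof.* Let $\bar\mu$ be the restriction of $\mu_1+\mu_2$ to a compact neighbourhood of $F$, and put $f=d\mu_1/d\bar\mu$ there. Consider the grid of dyadic boxes of size $2^{-k}\times\dots\times2^{-k}\times4^{-k}$, and its translates by $\{0,1/3\}^{n+1}$. Write $r(R)=2^{-k}$ for such a box. By the one-third trick, each small ball $Q_r(z)$ lies in a box $R$ of one of these grids with $r(R)\approx r$.

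Let $f_R$ and $\Delta_Rf$ be the averages and martingale differences with respect to $\bar\mu$. For $\bar\mu(R)>0$, put
$$\alpha_R=\frac1{\bar\mu(R)}\sum_{S\subset R}\frac{r(S)}{r(R)}\|\Delta_Sf\|_{L^1(\bar\mu)}.$$
By Cauchy–Schwarz,
$$\alpha_R^2\,\bar\mu(R)\le2\sum_{S\subset R}\frac{r(S)}{r(R)}\|\Delta_Sf\|_{L^2(\bar\mu)}^2.$$
So in each grid $\sum_R\alpha_R^2\bar\mu(R)\le4\|f\|^2_{L^2(\bar\mu)}$. Hence $\sum_{R\ni z}\alpha_R^2<\infty$ for $\bar\mu$-a.e. $z$.

Let $\varphi$ be a test function for $\alpha(z,r)$, and let $R\supset Q_r(z)$ be as above. Each $\Delta_Sf$ has mean zero, so
$$\Big|\int\varphi\,(f-f_R)\,d\bar\mu\Big|\le C\alpha_R\,\bar\mu(R).$$
Moreover $(f-f_R)\bar\mu=(1-f_R)\mu_1-f_R\mu_2$. With (5.3), this gives $\alpha(z,r)\le C\alpha_R/(f_R(1-f_R))$. Finally, $f_R\to f(z)\in(0,1)$ for $\mu$-a.e. $z\in F$. ∎

By this lemma and (D), we may shrink $F$ so that $\sum_k(\alpha+\operatorname{osc})(z,r_k)^2$ is bounded on $F$.

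To apply Lemma 3.1 we need (3.1), and Kato's inequality is no longer available. Instead we control the layer near the plane by the excess at smaller scales. The resulting term will be absorbed after summation.

Let $\pi(y)$ be a Borel choice of a point of $F$ nearest to $y$. Put
$$F_k=\{y:\operatorname{dist}(y,F)<r_k/8\},\qquad g_k(y)=\begin{cases}e(\pi(y),r_k)^2,&y\in F_k,\\1,&y\notin F_k.\end{cases}$$

**Lemma 6.2.** *For every $\eta>0$ there is $K$ such that, for $z\in F$ and $k\ge K$,*
$$e(z,\theta r_k)^2\le\tfrac14e(z,r_k)^2+\eta\sum_{l\ge1}\frac{2^{-l}}{\mu(Q_{r_k/2}(z))}\int_{Q_{r_k/2}(z)}g_{k+l}\,d\mu+K(\alpha+\operatorname{osc})(z,r_k)^2.$$

*Proof.* Suppose this fails with $K=j$, at $z_j\in F$ and $k_j\ge j$. Rescale $Q_{r_{k_j}}(z_j)$ to $Q_1$, and mark rescaled objects with $j$.

Nearly optimal models have $\ell(0)\to0$. So $0<e^j(0,\theta)\le Ce^j(0,1)$. Choose a model with error $\varepsilon_j\le2e^j(0,1)$, and normalize it to $(1,1,x_n-c_j)$. Then $\varepsilon_j,c_j\to0$.

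Each term on the right of the failed inequality is at most $C\varepsilon_j^2$. Hence $(\alpha^j+\operatorname{osc}^j)(0,1)=o(\varepsilon_j)$. Also, if $g_l^j$ is the rescaling of $g_{k_j+l}$,
$$\int_{Q_{1/2}}g_l^j\,d\mu^j\le C2^l\varepsilon_j^2,\tag{6.1}$$
where $C$ depends on $\eta$ but not on $l$ or $j$.

We verify (3.1). Fix $\rho=2^{-l}\le1/4$, and let $Y$ be a maximal $\rho/4$-separated subset of $Q_{1/4}\cap\{x_n=0\}$. The balls $Q_{\rho/8}(p)$, $p\in Y$, are disjoint. By (2.3), each has $\mu^j$-measure at least $c\rho^{n+1}$ for large $j$. By (6.1), there are $y_p\in Q_{\rho/8}(p)$ with
$$\sum_p\rho^{n+1}g_l^j(y_p)\le C\varepsilon_j^2/\rho.$$
For large $j$, every $g_l^j(y_p)$ is less than $1$. By the definition of $g_l^j$, there are then points $z_p\in Q_{\rho/4}(p)$ with $g_l^j(y_p)=e^j(z_p,\rho)^2$. The balls $Q_\rho(z_p)$ cover $Q_{1/4}\cap\{|x_n|<\rho/4\}$.

On each $Q_\rho(z_p)$, take a model $(a_1',a_2',\ell')$ with error at most $e^j(z_p,\rho)+\varepsilon_j$. By Lemma 2.2, for large $j$ we have $a_i'\le2$ and $|a_i'\ell_i'-\ell_i^j|\le C_\rho\varepsilon_j$ on that ball. Thus, for $\tau<\rho/4$, Cauchy–Schwarz gives
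$$\begin{aligned}\int_{Q_{1/4}\cap\{|x_n|<\tau\}}|u_i^j-\ell_i^j|&\le C\sum_p\rho^{n+3}\big(e^j(z_p,\rho)+\varepsilon_j\big)+C_\rho\tau\varepsilon_j\\&\le\big(C\rho^{3/2}+C_\rho\tau\big)\varepsilon_j.\end{aligned}$$
Divide by $\varepsilon_j$. Let $j\to\infty$, then $\tau\to0$, then $\rho\to0$. This proves (3.1).

Lemma 3.1 now gives $\limsup e^j(0,\theta)/e^j(0,1)\le2C_0\theta\le1/4$. But the failed inequality makes this ratio larger than $1/2$. ∎

**Proposition 6.3.** *For $\mu$-a.e. $z\in F$, we have $\sum_ke(z,r_k)^2<\infty$.*

*Proof.* Put $S_k=\int_{F_k}g_k\,d\mu$. This sequence is bounded. Apply Lemma 6.2 at $z=\pi(y)$, and integrate over $y\in F_{k+m}$, recalling that $\theta=2^{-m}$. By Fubini and (5.3),
$$S_{k+m}\le\tfrac14S_k+C_1\eta\sum_{l\ge1}2^{-l}\big(S_{k+l}+\mu(F_{k-2}\setminus F_{k+l})\big)+t_k,$$
where $\sum t_k<\infty$ and $C_1$ depends only on the constant in (5.3).

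Choose $\eta=1/(4C_1)$, take $k_0\ge K$, and put $Z_N=\sum_{k=k_0}^NS_k$. Shifting the index by $l$ changes this sum by at most $Cl$. Also $\sum_k\mu(F_{k-2}\setminus F_{k+l})\le Cl$. Summing over $k$ therefore gives $Z_N\le\frac12Z_N+C$, with $C$ independent of $N$. So $\sum_kS_k<\infty$, and $S_k\ge\int_Fe(z,r_k)^2\,d\mu$. ∎

## 7. Graphs and absolute continuity

Put $\beta_k(z)=(e+\operatorname{osc})(z,2^{12}r_k)+r_k$. Shrink $F$ so that $\sum_k\beta_k^2$ converges uniformly on $F$. For $z\in F$, choose a model on $Q_{2^{10}r_k}(z)$ with error at most $e(z,2^{10}r_k)+r_k$. Denote its affine function, normal and surface measure by $\ell_{k,z}$, $\nu_{k,z}$ and $\sigma_{k,z}$. Then $\ell_{k,z}(z)=o(r_k)$, uniformly on $F$.

Let $y,z\in F$, $\|y-z\|\le100r_k$ and $|k-k'|\le1$. Restricting nearly optimal models shows that $e(z,2^{10}r_{k'})\le C\beta_k(y)$ and $\beta_k(y)\le C\beta_{k-1}(z)$. So Lemma 2.2, applied on $Q_{2^8r_k}(y)$, gives
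$$|\nu_{k,y}-\nu_{k',z}|+r_k^{-1}|\ell_{k,y}(y)-\ell_{k',z}(y)|\le C\beta_k(y)\le C\beta_{k-1}(z).\tag{7.1}$$
By (2.3), there are numbers $\Theta_{k,y}\approx\mu(Q_{r_k}(y))/r_k^{n+1}$ such that, for $\varphi\in C_c^\infty(Q_{100r_k}(y))$,
$$\Big|\int\varphi\,d(\mu-\Theta_{k,y}\sigma_{k,y})\Big|\le C\beta_k(y)\,\mu(Q_{r_k}(y))\,\|\varphi\|_{r_k}.\tag{7.2}$$

Let $X_k$ be a maximal $r_k$-separated subset of $F$, and put $\mathcal B_k=\sum_{y\in X_k}\beta_k(y)1_{Q_{20r_k}(y)}$. By (7.1), $\mathcal B_k\le C\beta_{k-1}\circ\pi$. Hence
$$\sum_k\mathcal B_k^2\le C\ \text{ everywhere},\qquad\sum_k\sum_{y\in X_k}\beta_k(y)^2\mu(Q_{r_k}(y))<\infty.\tag{7.3}$$

Choose smooth $\chi_{k,y}\ge0$, $y\in X_k$, supported in $Q_{5r_k}(y)$ and with scale-invariant derivative bounds. Arrange that $\chi_{k,y}\ge c$ on $Q_{r_k}(y)$, and that $\sum_y\chi_{k,y}=1$ on $U_k=\{\operatorname{dist}(\cdot,F)<3r_k\}$. Define
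$$H_k=\sum_y\chi_{k,y}\ell_{k,y},\qquad d_{k,y}=\chi_{k,y}(\ell_{k,y}-H_{k-1}),\qquad d_k=\sum_yd_{k,y}.$$
Since $\operatorname{supp}\chi_{k,y}\subset U_{k-1}$, (7.1) gives
$$\|d_{k,y}\circ T_{r_k}\|_{C^3}\le C\beta_k(y)r_k,\qquad d_k=H_k-H_{k-1}\ \text{ on }U_k.\tag{7.4}$$

### Step 1. The normals $\nu_{k,z}$ converge for $\mu$-a.e. $z\in F$

The tangential gradient $(I-\nu_{k,y}\otimes\nu_{k,y})\nabla d_{k,y}$ has integral zero against $\sigma_{k,y}$. By (7.2) and (7.4), its $\mu$-integral is $O(\beta_k(y)^2\mu(Q_{r_k}(y)))$. So there are vectors $c_{k,y}=O(\beta_k(y)^2)$ such that
$$b_{k,y}=(I-\nu_{k,y}\otimes\nu_{k,y})\nabla d_{k,y}-c_{k,y}\chi_{k,y}\quad\text{satisfies}\quad\int b_{k,y}\,d\mu=0.$$

Put $b_k=\sum_yb_{k,y}$ and $N_k=\nabla H_k/|\nabla H_k|$. For $z\in F$ we have $\nabla H_k(z)=\nu_{k,z}+O(\beta_k(z))$. Taylor's formula for $\xi/|\xi|$ at $\nu_{k,z}$, with (7.1) and (7.4), gives
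$$N_k(z)-N_{k-1}(z)=b_k(z)+O(\beta_{k-1}(z)^2).$$
It therefore suffices to show that $\sum b_k$ converges a.e. on $F$.

For $j\le k$, the cancellation of $b_{k,y}$ and the smoothness of $b_j$ give
$$\Big|\int b_j\cdot b_k\,d\mu\Big|\le C2^{j-k}\int\mathcal B_j\mathcal B_k\,d\mu.$$
By (7.3), $\sum b_k$ converges in $L^2(\mu)$ to some function $b$.

Let $\mathcal A_jf(z)$ be the $\mu$-average of $f$ against a standard smooth bump on $Q_{r_j}(z)$. For $z\in F$, smoothness and cancellation, with (5.3), give
$$|b_k(z)-\mathcal A_jb_k(z)|\le C2^{k-j}\sup_F\beta_k\quad(k\le j),\qquad|\mathcal A_jb_k(z)|\le C2^{j-k}\sup_F\beta_k\quad(k>j).$$
Since $\sup_F\beta_k\to0$, it follows that $\sum_{k\le j}b_k(z)-\mathcal A_jb(z)\to0$. By differentiation and (5.3), $\mathcal A_jb\to b$ a.e. on $F$. This completes Step 1.

### Step 2. Regular graphs

Apply Egorov's theorem, cover $F$ by finitely many compact pieces, and rotate. We may then assume that $\operatorname{diam}F\le r_{k_0}$, and that
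$$|\nu_{k,z}-e_n|\le\tfrac1{100},\qquad|\ell_{k,z}(y)|\le\tfrac1{100}r_k$$
whenever $k\ge k_0$, $y,z\in F$ and $\|y-z\|\le r_k$. Choose the nets $X_k$ and the neighbourhoods $F_k$ again for this $F$. Estimates (7.1)–(7.3) remain valid.

Taking $r_k/2<\|y-z\|\le r_k$ shows that the $n$-th coordinates of $y,z\in F$ differ by at most $\|y-z\|/10$. So $\Pi(x,t)=(x',t)$ satisfies
$$\|\Pi y-\Pi z\|\ge\tfrac9{10}\|y-z\|\qquad(y,z\in F).\tag{7.5}$$

Repeat the construction of $\chi_{k,y}$, $U_k$, $H_k$ and $d_{k,y}$ in the base space $\mathbb R^{n-1}\times\mathbb R$. Replace $F$ by $\Pi F$, the centres $y$ by $\Pi y$, and $\ell_{k,y}$ by the affine function of $x'$ whose graph is $\{\ell_{k,y}=0\}$. By (7.1) and (7.5), (7.4) still holds. As in (7.3),
$$\sum_{k,y}\beta_k(y)^2\,1_{\operatorname{supp}\chi_{k,y}}\le C.\tag{7.6}$$

Define $\psi_k=H_{k_0}+\sum_{k_0<j\le k}d_j$ and $\psi=\lim\psi_k$. The limit is uniform and has compact support. By induction, $\psi_k=H_k$ on $U_k$. So $F$ lies on the graph of $\psi$.

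On $U_k$ we have $|\nabla\psi_{k+1}|=|\nabla(H_k+d_{k+1})|\le C$. Outside $\operatorname{supp}d_{k+1}\subset U_k$ we have $\psi_{k+1}=\psi_k$. Hence the $\psi_k$ are uniformly Lipschitz in $x'$. Also
$$|\psi(x',t+s)-\psi(x',t)|\le C\sum_k\min(r_k,|s|/r_k)\le C|s|^{1/2}.$$

It remains to show that $D\psi\in\mathrm{BMO}$, where $D=D_t^{1/2}$. The function $DH_{k_0}$ is bounded. Fix a parabolic ball $Q$ of radius $R$ in the base, and split the $d_{k,y}$ into three groups.

* **$r_k>R$.** Apply $\|Df\|_\infty^2\le C\|f\|_\infty\|\partial_tf\|_\infty$ to $\nabla d_k$ and $\partial_td_k$. It shows that the oscillation of $Dd_k$ on $Q$ is at most $CR/r_k$. These bounds sum to $C$.
* **$r_k\le R$, with support disjoint from $2Q$.** The sum of these terms is bounded by $CR$ and vanishes on $2Q$. The kernel of $D$ is $c|t-s|^{-3/2}$, so their contribution is bounded by $C$ on $Q$.
* **$r_k\le R$, with support meeting $2Q$.** Let $f_k$ be the sum of these terms in generation $k$. Put $s_k^2=\sum\beta_k(y)^2r_k^{n+1}$, summed over the same terms. By (7.6), $\sum s_k^2\le C|Q|$. For $j\le k$,
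$$\Big|\int Df_j\,Df_k\Big|\le C\|\partial_tf_j\|_2\|f_k\|_2\le C2^{j-k}s_js_k.$$
Hence $\|D\sum f_k\|_2^2\le C|Q|$.

Thus $F$ is contained in a regular graph.

### Step 3. Absolute continuity

Let $\xi_k$ be the parabolic dilates of a smooth probability density on the base, with $\xi_k$ supported in the ball of radius $r_k$. Put $\phi_k=\xi_k*\xi_{k+1}*\cdots$. This is a smooth probability density with scale-invariant bounds, supported in the ball of radius $2r_k$. Define
$$m_k=\Pi_*(\mu|_{F_k}),\qquad f_k=\phi_k*m_k,\qquad h_k=\phi_{k+1}*m_k.$$
Then $f_k=\xi_k*h_k$ and $f_{k+1}\le h_k$.

The increasing function $\Phi(s)=(1+s)\log(1+s)$ satisfies
$$\Phi(b)-\Phi(a)-\Phi'(a)(b-a)\le\frac{(b-a)^2}{1+a}\qquad(a,b\ge0).$$
Put $a=f_k(p)$ and $b=h_k(q)$, and integrate against $\xi_k(p-q)\,dq\,dp$. The linear term vanishes, and we get
$$\int\Phi(f_{k+1})-\int\Phi(f_k)\le\int J_k,\qquad J_k(p)=\int\xi_k(p-q)\frac{(h_k(q)-f_k(p))^2}{1+f_k(p)}\,dq.\tag{7.7}$$

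We have $J_k(p)=0$ unless $\|p-\Pi y\|\le4r_k$ for some $y\in X_k$. Fix such $p$ and $y$, and let $\|q-p\|\le r_k$. By (7.5), the points $\zeta\in F_k\cup\{\ell_{k,y}=0\}$ with $\phi_{k+1}(q-\Pi\zeta)\ne0$ lie in $Q_{10r_k}(y)$.

Apply (7.2) to $\phi_{k+1}(q-\Pi\zeta)$ times a cutoff that equals $1$ on $Q_{10r_k}(y)$ and is supported in $Q_{20r_k}(y)$. With $M=\Theta_{k,y}/(\nu_{k,y}\cdot e_n)$, this gives
$$|h_k(q)-M|\le CM\big(\beta_k(y)+\gamma_{k,y}\big),\qquad\gamma_{k,y}=\frac{\mu(Q_{20r_k}(y)\setminus F_k)}{\mu(Q_{r_k}(y))}\le C.$$

It follows that $J_k(p)\le CM(\beta_k(y)+\gamma_{k,y})^2$. Indeed, if $\beta_k(y)+\gamma_{k,y}$ is small, then $f_k(p)\ge M/2$. Otherwise, use $h_k(q)\le CM$ to get $J_k(p)\le(\xi_k*h_k^2)(p)/(1+f_k(p))\le CM$. Therefore
$$\sum_k\int J_k\le C\sum_k\sum_{y\in X_k}\beta_k(y)^2\mu(Q_{r_k}(y))+C\sum_k\mu(F_{k-8}\setminus F_k)<\infty.$$

By (7.7), $\sup_k\int\Phi(f_k)<\infty$, so the $f_k$ are uniformly integrable. They converge weakly to $\Pi_*(\mu|_F)$, which is thus absolutely continuous with respect to Lebesgue measure. Since $\Pi$ maps $\mathcal H_p^{n+1}$-null sets to Lebesgue null sets, $\mu|_F\ll\mathcal H_p^{n+1}$.

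This completes the proof of Theorem C, and hence of Theorems A and B. ∎

## 8. Sharpness

The following is a symmetric version of the classical one-phase examples in [CFK, FJK].

**Proposition 8.1.** *Let $\eta:(0,1]\to(0,1]$ be nondecreasing, with $\eta(r)/\sqrt r$ nonincreasing and $\int_0^1\eta^2\,dr/r=\infty$. There is an elliptic matrix $A$ on $\mathbb R^2$, with $|A(x,y)-I|\le C\eta(|y|)$ for $0<|y|\le1$, for which the following holds. There are Jordan domains on opposite sides of a segment of $\{y=0\}$ whose elliptic measures agree on the segment, are nonzero there, and are singular to length there.*

*Proof.* Put $a_k=c\,\eta(4^{-k})$, with $c$ small. Take a smooth even cutoff $0\le\chi\le1$ that equals $1$ on $[-\frac12,\frac12]$ and is supported in $(-1,1)$. For $y\ne0$, define
$$\rho(x,y)=\prod_{k\ge1}\big(1+a_k\chi(4^ky)\cos4^kx\big),\qquad\Psi(x,y)=\Big(\int_0^x\rho(s,y)\,ds,\ y\rho(x,y)\Big).$$

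Let $4^{-k-1}<|y|\le4^{-k}$. Then $|y|\,|\nabla\log\rho|\le C\sum_{j\le k}4^{j-k}a_j\le Ca_k$. The even function $P=\prod_{j<k}(1+a_j\cos4^jx)$ satisfies $|P^{(l)}|\le(4^k/3)^lP$ for all $l$. Repeated integration by parts gives $|\int_0^xP(s)\cos4^ks\,ds|\le C4^{-k}P(x)$. Hence
$$D\Psi=\rho\,\big(I+O(c\,\eta(|y|))\big).$$
For small $c$, the map $\Psi$ is therefore strictly monotone on each open half-plane.

Also $\int_0^{|y|}\rho(x,s)\,ds\le2|y|\rho(x,y)\to0$ uniformly as $y\to0$. So $\Psi$ extends continuously to the axis. There it is the distribution function of the Riesz product $\prod(1+a_k\cos4^kx)$, which is singular because $\sum a_k^2=\infty$ [Zy, Ch. V, §7].

This distribution function is strictly increasing. Indeed, for small $y>0$ we have $|\Psi_1(x,0)-\Psi_1(x,y)|\le Cc\,y\rho(x,y)$, whereas $\Psi_1(x+y,y)-\Psi_1(x,y)\approx y\rho(x,y)$.

Thus $\Psi$ is a homeomorphism onto an open set, and it commutes with reflection in the axis. Let $\Omega_1,\Omega_2$ be the preimages of the upper and lower halves of a small disc about $0$. Put $A=(\det D\Psi)(D\Psi^TD\Psi)^{-1}$. Solutions of $\operatorname{div}A\nabla u=0$ in $\Omega_i$ are harmonic functions composed with $\Psi$. With symmetric poles, the two elliptic measures therefore agree on the common segment, and there they are equivalent to the Riesz product. ∎
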